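# Polynomial convergence and universality of Liouville first passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma\in(0,2)$, Liouville first passage percolation (LFPP), normalized by a pure power, converges to the Liouville quantum gravity (LQG) metric at a polynomial rate. This holds for general mollifiers, for circle averages, and for the discrete Gaussian free field on $\mathbb Z^2$. In particular the usual normalizing constants satisfy $\mathfrak a_\varepsilon\sim c\,\varepsilon^{1-\xi Q}$, as predicted by Ding and Gwynne.

## 1. Introduction

Fix $\gamma\in(0,2)$ and put $\xi=\gamma/d_\gamma$ and $Q=2/\gamma+\gamma/2>2$. Let $h$ be a whole-plane Gaussian free field (GFF) with circle averages $h_r(z)$ and $h_1(0)=0$. Let $D=D_h$ be its LQG metric.

A *kernel* $\phi$ is either the uniform probability measure on the unit circle, or a real $C^1$ function with $\int\phi=1$ and $|\phi(x)|+|\nabla\phi(x)|\le C(1+|x|)^{-3}$. Let $\phi_\varepsilon$ be its rescaling to scale $\varepsilon$. Continuum and lattice LFPP are
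$$D^{\phi,\varepsilon}(u,v)=\inf_{P:u\to v}\int_Pe^{\xi h*\phi_\varepsilon}|dz|,\qquad T^{\phi,\varepsilon}(u,v)=\inf_{\pi:u\to v}\sum_{x\in\pi}e^{\xi h*\phi_\varepsilon(x)},$$
where $\pi$ runs over nearest-neighbour paths in $\varepsilon\mathbb Z^2$. For the heat kernel, $\mathfrak a_\varepsilon$ is the median $D^{\phi,\varepsilon}$-crossing distance of the unit square.

### Previous results

For the heat kernel, the following is known.

* Ding, Dubédat, Dunlap and Falconet [DDDF] proved tightness of $\mathfrak a_\varepsilon^{-1}D^{\phi,\varepsilon}$.
* Dubédat, Falconet, Gwynne, Pfeffer and Sun [DFGPS, Theorem 1.2] proved subsequential convergence in probability to a weak LQG metric.
* Gwynne and Miller [GM] removed the subsequence, and Devlin [De] proved almost sure convergence. Neither gives a rate.
* Ding and Gwynne [DG1] determined $\mathfrak a_\varepsilon$ up to a power of $\log(1/\varepsilon)$ and predicted $\mathfrak a_\varepsilon\sim c\varepsilon^{1-\xi Q}$. The best bound is $\mathfrak a_\varepsilon=\varepsilon^{1-\xi Q}(\log 1/\varepsilon)^{o(1)}$ [De].

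For other kernels, tightness is left open in [DFGPS, Remark 1.1] and in [De]. For the discrete GFF, Ang [A] identified the distance exponent. The recent preprint [O] proves convergence of certain planar maps to LQG through a qualitative rigidity theorem, and asserts neither a rate nor a power law.

### New results

**Theorem 1.** For every kernel $\phi$ there are $c,c',\alpha>0$ such that, for every bounded $Z\subset\mathbb C$, with probability $1-O(\varepsilon^\alpha)$,
$$\sup_{u,v\in Z}\big|\varepsilon^{\xi Q-1}D^{\phi,\varepsilon}(u,v)-cD(u,v)\big|\le\varepsilon^\alpha,\qquad \sup_{u,v\in Z\cap\varepsilon\mathbb Z^2}\big|\varepsilon^{\xi Q}T^{\phi,\varepsilon}(u,v)-c'D(u,v)\big|\le\varepsilon^\alpha .$$

**Corollary 2.**

(a) The ratio $\mathfrak a_\varepsilon/\varepsilon^{1-\xi Q}$ converges to a positive finite limit.

(b) Consider the discrete GFF on $\varepsilon\mathbb Z^2$, with covariance $2\pi$ times the inverse graph Laplacian. Normalize both it and $h$ to have mean zero on $[-1,1]^2$. They can be coupled so that the lattice estimate of Theorem 1 holds with the discrete GFF in place of $h*\phi_\varepsilon$.

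The exponent $\alpha$ is not explicit, and the proof uses $\gamma<2$.

### Method

Section 4 shows that an additive error between LFPP and $D$ can be halved by moving up one scale, at the price of a proportional change in the Lipschitz constants. Sections 5–7 show that the gap between the upper and lower Lipschitz constants contracts by a fixed factor in boundedly many scales, however small it already is.

Several ideas come from earlier work. Playing two optimal Lipschitz constants against each other, and steering geodesics with bump functions, come from [GM, DG2]. Iterated improvement of Lipschitz constants appears in [De]. The counting in Section 6 is related to [BeK, DG2]. The X-shaped configuration of geodesics in Section 7 is an idea of Miller and Qian [MQ2], used for LQG in [BhK].

## 2. Conventions and inputs

Write $S_R(z)=z+(-R,R)^2$, $B_R(z)$ for the open disc, and $E^\beta$ for the open $\beta$-neighbourhood of a set $E$. Put
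$$W_R(z)=R^{\xi Q}e^{\xi h_{4R}(z)},\qquad q=Q/\xi .$$
We omit $z$ when $z=0$. Let $\mathcal F(E)$ be generated by $h|_E$ modulo constants. All $\sigma$-algebras are completed, and we use measurable projection and selection without comment. The distance between two paths is the uniform distance modulo reparametrization.

A *length* $\ell$ assigns to each path a number $\ell(P)\in[0,\infty]$, additively under concatenation and independently of parametrization and direction. We write $\ell(u,v;O)$ for the infimum over paths from $u$ to $v$ in $O$, omitting $O=\mathbb C$. The metric $D$ defines a length. So does a density, with non-rectifiable paths given length $\infty$.

### The field

**(G1)** If $B_r(z)\subset B_R$, then $h_r(z)-h_R(0)$ is centred Gaussian with variance $\log(R/r)$ and is independent of $\mathcal F(\overline B_r(z))$. Hence
$$\mathbb E\big[(W_r(z)/W_R)^q\big]=(r/R)^{Q^2/2}\quad\text{if }B_{4r}(z)\subset B_{4R}.\tag{1}$$
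Note that $Q^2/2>2$.

**(G2)** Let $Y,Y'$ be measurable for $\mathcal F(\overline B_r(z))$ and $\mathcal F(\mathbb C\setminus B_R(z))$ respectively, and let $\varrho=r/R<1$. Then
$$\mathbb E|YY'|\le\|Y\|_{1+\varrho}\|Y'\|_{1+\varrho},\qquad|\operatorname{Cov}(Y,Y')|\le\varrho\|Y\|_2\|Y'\|_2 .$$
Indeed, in log-polar coordinates the radial part of $h$ has independent increments, and the other Fourier modes are independent Ornstein–Uhlenbeck processes of rates $1,2,\dots$. So the two Gaussian spaces have correlation at most $\varrho$. The inequalities are then those of Nelson and Gebelein [J].

### The metric

**(D1)** $D$ is a length metric inducing the Euclidean topology, and closed bounded sets are compact. It is local and translation covariant. Adding a continuous $f$ to $h$ multiplies its length element by $e^{\xi f}$, and $D_h(r\cdot,r\cdot)=D_{h(r\cdot)+Q\log r}$. See [GM] and [DFGPS, Lemma 3.8]. Two fixed points are a.s. joined by a unique geodesic [MQ1].

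**(D2)** The internal $D$-diameter of $S_R$, divided by $W_R$, has finite moments of all orders below $4/(\gamma\xi)$, a number larger than $q$. The ratio $W_R/D(\partial S_{R/4},\partial S_{R/2})$ has all moments [DFGPS, Propositions 3.1 and 3.10].

**(D3)** There are $\chi,\chi'>0$ such that a.s., for sufficiently close $u,v$ in any given compact set,
$$|u-v|^{\chi'}\le D(u,v)\le D(u,v;B_{2|u-v|}(u))\le|u-v|^\chi$$
[DFGPS, Proposition 3.18 and Lemma 3.20]. Chaining along radii shows that the internal diameters of discs tend to zero with their radii, locally uniformly.

**(D4)** Fix $x$. A.s. each neighbourhood $U$ of $x$ contains a neighbourhood $U'$ of $x$ and a point through which all geodesics from $U'$ to $\mathbb C\setminus U$ pass [GPS, Theorem 1.2].

Put
$$\omega_R(\rho)=\sup\{D(u,v;S_R):u,v\in S_R,\ |u-v|_\infty\le\rho R\},\qquad\omega_R=\omega_R(2).$$
Cover $S_R$ by $O(\rho^{-2})$ overlapping subsquares of side $4\rho R$. By (G1) and (D2),
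$$\|\omega_R(\rho)/W_R\|_q^q\le C\rho^{Q^2/2-2}.\tag{2}$$

## 3. A general theorem

A *rule* measurably assigns to $h$ a locally bounded Borel function $\Phi_h$ on $\mathbb C$, commuting with $\mathbb Z^2$-translations and with addition of constants. It has *range* $t$ if $\Phi_h|_O$ is determined by $h|_{O^t}$ for each open $O$.

A rule $\Phi$ is a *scheme* if for all large $t$ there is a rule $\Phi^t$ of range $t$ such that, for every $p>0$:

* **(S1)** $\mathbb E\exp\big(p\sup_{[0,1]^2}|\Psi_h-h_4(0)|\big)$ is bounded over $\Psi=\Phi$ and all $\Psi=\Phi^t$;
* **(S2)** $\mathbb P\big(\sup_{[0,1]^2}|\Phi_h-\Phi_h^t|>t^{-1/3}\big)=O(t^{-p})$.

Let $d=d_h$ be the length with density $e^{\xi\Phi_h}$.

**Theorem 3.** For every scheme there are $c,\alpha>0$ such that, as $R\to\infty$,
$$\mathbb P\Big(\sup_{u,v\in S_R}|d(u,v)-cD(u,v)|>R^{-\alpha}W_R\Big)=O(R^{-\alpha}).$$

**Proof of Theorem 1.** We first check that $\Phi_h=h*\phi$ is a scheme. The circle average has finite range. For the other kernels, cut $\phi$ off smoothly at radius $t/2$ and renormalize its integral. The difference $\psi$ from $\phi$ has mean zero and satisfies $|\psi|+|\nabla\psi|\le Ct^{-1/2}(1+|x|)^{-5/2}$. Thus $h*\psi$ has variance $O(1/t)$ and increments of variance $O(|x-y|^2/t)$. The Dudley and Borell–TIS inequalities give (S2), and likewise (S1).

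Apply Theorem 3 to $h(\varepsilon\cdot)+Q\log\varepsilon$ with $R=A/\varepsilon$, where $Z\subset S_A$. By (D1) this gives the first estimate, after decreasing $\alpha$.

For the second, give each vertex of $\mathbb Z^2$ the weight $e^{\xi h*\phi}$. Define a density equal on each edge to the mean of its two vertex weights, and on each open face to twice the largest value on its edges. This is again a scheme.

An excursion into a face can be moved to the boundary of the face at no extra cost. So $d$-distances between vertices are edge-weighted graph distances. These differ from the vertex-weighted distances by half the two endpoint weights. After rescaling, the largest such weight over $Z$ has $q$-th moment at most $\varepsilon^{Q^2/2-2-o(1)}$, so it is negligible. ∎

**Proof of Corollary 2.** Part (a) follows from Theorem 1 and the convergence of $\mathfrak a_\varepsilon^{-1}D^{\phi,\varepsilon}$ [GM].

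For (b), let $\sigma(\omega)=4-2\cos\omega_1-2\cos\omega_2$. Choose a smooth even function $\vartheta$, supported in $(-3\pi/2,3\pi/2)^2$ and equal to $1$ near $0$, with $\sum_{k\in\mathbb Z^2}\vartheta(\omega+2\pi k)^2=1$. Define
$$\widehat\phi(\omega)=\vartheta(\omega)|\omega|/\sqrt{\sigma(\omega)} .$$
Its derivatives of order at most three are $O(|\omega|^{-1})$, hence integrable. The same holds for $\omega\widehat\phi(\omega)$. So $\phi$ is a kernel.

The spectral density of $h$ is $2\pi/|\omega|^2$, so that of $(h*\phi)|_{\mathbb Z^2}$ is $2\pi/\sigma$. Thus $(h*\phi_\varepsilon)|_{\varepsilon\mathbb Z^2}$ is exactly the discrete GFF modulo constants.

Its lattice mean on $[-1,1]^2$, minus the mean of $h$ there, is the pairing of $h$ with a function whose Fourier transform is $O(\min(\varepsilon|\omega|,|\omega|^{-1}))$. This pairing has variance $O(\varepsilon)$, so fixing the additive constants only changes $\alpha$. ∎

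The rest of the paper proves Theorem 3.

## 4. Reducing additive errors

In Sections 4 and 5, Euclidean diameters are taken in the sup norm.

A *chain* in $S_R(z)$ is a sequence of paths $P_i:u_i\to v_i$ in $S_R(z)$, $1\le i\le m$, such that either $m=1$ or every $P_i$ has diameter at least $R/8$. Given a *source* length $\ell_1$ and a *target* length $\ell_2$, put
$$\mathrm{len}=\sum_i\ell_1(P_i),\qquad\mathrm{cost}=\min\sum_{[i,j]}\ell_2(u_i,v_j;S_{2R}(z)).$$
The minimum is over partitions of $\{1,\dots,m\}$ into intervals $[i,j]$. The *error* is
$$X_R(z)=\sup_{\text{chains}}(\mathrm{cost}-\mathrm{len})\ge0 .$$
Chains allow us to pay only once for a square that a path visits many times.

For a length $\ell$ and $s\in\mathbb R$ we use two choices:
$$(+):\ (\ell_1,\ell_2)=(D,e^{-s}\ell),\qquad(-):\ (\ell_1,\ell_2)=(e^{-s}\ell,D).$$
Write $e_R^\pm(\ell,s)=\|X_R/W_R\|_q$. Then $e^+$ decreases and $e^-$ increases in $s$. In both cases,
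$$\ell_2(u,v;S_{2R})\le\omega_R(\rho)+X_R\qquad(u,v\in S_R,\ |u-v|_\infty\le\rho R).\tag{3}$$
In particular every chain has $\mathrm{cost}\le\omega_R+X_R$.

Suppose $\ell$ comes from a rule satisfying (S1). Then, for fixed $R$,
$$e^\pm_R(\ell,\pm s)\to0\quad\text{as }s\to\infty.\tag{4}$$
This is immediate for $(+)$. For $(-)$, the density is bounded below on $S_R$. So for large $s$, only single paths of diameter less than $\rho R$ can have positive error. Now use (2) and domination by $\omega_R$.

Call $\ell$ *local of range $t$* if it is $\mathbb Z^2$-covariant, is multiplied by $e^{\xi c}$ when a constant $c$ is added to $h$, and is determined on each open $O$ by $h|_{O^t}$.

**Lemma 4.** There are an even integer $L\ge4^6$ and $K\ge1$, depending only on $\gamma$, with the following property. If $R$ is an even integer, $\ell$ is local of range at most $R$, and $0<\eta\le1/K$, then
$$e_R^\pm(\ell,s)\le3\eta\quad\Longrightarrow\quad e_{LR}^\pm(\ell,s\pm K\eta)\le\eta/8 .$$

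*Proof.* Let $z$ range over $(R/2)\mathbb Z^2\cap\overline S_{LR}$. At parameter $s$, put $X_z=X_R(z)$, $M=\max X_z$ and $S=\sum X_z$. Let $\theta=K\eta\le1$. At parameter $s\pm\theta$, the error of a chain is at most $(\mathrm{cost}-(1+\theta)\mathrm{len})_+$, with cost and len computed at $s$.

A single path of diameter less than $R/8$ lies in some $S_R(z)$, so its error is at most $M$.

For any other chain in $S_{LR}$, cut its paths into pieces of diameter between $R/8$ and $R/4$. Assign each piece to a square $S_R(z)$ containing it. View the chain as an itinerary made of these pieces and of free jumps from $v_i$ to $u_{i+1}$.

Process the points $z$ one at a time. The surviving pieces assigned to $z$ form a chain in $S_R(z)$. For each interval of its optimal partition, replace the entire itinerary from the start of the first piece to the end of the last by one step, priced at the target distance. This raises the total price by at most $X_z$.

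At the end only target steps and free jumps remain. By the triangle inequality, $\mathrm{cost}\le\mathrm{len}+S$.

Let $\mu$ be the infimum of $D(u,v)$ over $u,v\in S_{LR}$ with $|u-v|_\infty\ge R/8$. Considering one piece shows that $\mathrm{len}\ge\mu-S$, for either sign. So the new error $X'$ satisfies
$$X'\le M+S\,1_E,\qquad E=\{2S>\theta\mu\}.$$
Comparing each $X_z$ with the largest one gives, for an absolute constant $C_1$,
$$S\le C_1M+S',\qquad S'=\sum_{|z-z'|\ge12R}\sqrt{X_zX_{z'}} .$$

The variable $\bar X_z=X_z/W_R(z)$ is $\mathcal F(\overline B_{4R}(z))$-measurable and has $L^q$ norm at most $3\eta$. By (G1),
$$\|M/W_{LR}\|_q\le CL^{(2-Q^2/2)/q}\eta .$$
By (G2) with $\varrho=1/2$, we have $\|(\bar X_z\bar X_{z'})^{1/2}\|_{4q/3}\le3\eta$ for the pairs in $S'$. The weights are lognormal, so Hölder's inequality gives $\|S'/W_{LR}\|_{5q/4}\le C(L)\eta$. Therefore
$$\|X'/W_{LR}\|_q\le\Big(CL^{(2-Q^2/2)/q}+C(L)\,\mathbb P(E)^{1/(5q)}\Big)\eta .$$

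Choose $L$ so that the first term is at most $1/16$. The variable $S/(\eta W_{LR})$ has mean at most $C(L)$, and $\mu/W_{LR}$ is positive with a law depending only on $L$. So $\mathbb P(E)\to0$ uniformly as $K\to\infty$, and a large $K$ finishes the proof. ∎

We will need the following consequence. For $z\in r\mathbb Z^2$, the *cell* of $z$ is $\overline S_{r/2}(z)$. For an event $G$, let $G_z$ be its translate by $z$.

**Lemma 5.** There is $p_*=p_*(\gamma)>0$ such that for all $\rho,\epsilon>0$ there is $b>0$ with the following property. Let $G\in\mathcal F(B_{12r})$ have probability at least $1-p_*$, and let $N/r$ be large, depending only on $\rho,\epsilon,\gamma$. Then with probability at least $1-\epsilon$, every path $P\subset S_{2N}$ of diameter at least $\rho N$ satisfies
$$\sum_{z:\ P\text{ meets the cell of }z}W_r(z)1_{G_z}\ge bW_N .$$

*Proof.* Scale so that $r=1$. Let $\ell$ have density $W_1(z)1_{G_z}$ on the half-open cell of $z$. This length is local of range $13$.

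Apply (4) to the same density without the indicators, and bound the error by $\omega_L$ when some relevant $G_z$ fails. This gives $s$ and $p_*$, depending only on $\gamma$, with $e_L^-(\ell,s)\le1/K$. Iterating Lemma 4 gives $e^-_{L^k}(\ell,s-2)\le2^{1-k}$.

Take $R=L^k\in[3N,3LN)$. The cells met by $P$ contain a self-avoiding sequence of touching cells whose first and last centres $z,z'$ are at least $\rho N/2$ apart. The polygon through their centres has $\ell$-length at most $\sqrt2$ times the sum in the statement. Hence that sum is at least $e^{s-2}(D(z,z')-X_R)/\sqrt2$. The claim follows by scaling. ∎

Now return to the scheme. Put $R_k=L^k$ and $e_k^\pm(s)=e^\pm_{R_k}(d,s)$. Let $d_k$ be the length coming from $\Phi^{\sqrt{R_k}}$. By (S2), outside an event of probability $O(R_k^{-p})$ for every $p$,
$$\text{the densities of $d$ and $d_k$ agree on }S_{R_k^2}\text{ up to a factor }\exp(4^{-k}).\tag{5}$$

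**Lemma 6.** There is $k_0$ such that the following holds for $k\ge k_0$ and $2^{-k}\le\eta\le1/K$, assuming $s\ge-k$ in case $(+)$:
$$e_k^\pm(s)\le\eta\quad\Longrightarrow\quad e^\pm_{k+j}(s\pm2K\eta)\le2^{-j}\eta\ \text{ for all }j\ge0.$$

*Proof.* Let $R\in\{R_k,R_{k+1}\}$. On the event (5), exchanging $d$ and $d_k$ changes an error $X$ to at most $2X+C4^{-k}\omega_R$, by (3).

Off that event, the error is at most $\omega_R$ in case $(-)$. In case $(+)$, its ratio to $W_R$ has $L^{2q}$ norm $R^{O(1)}$, by (S1) and $s\ge-k$. So the exchange changes the norm $e$ to at most $2e+C4^{-k}$.

Pass to $d_k$, apply Lemma 4, and pass back. For large $k$ this gives $e^\pm_{k+1}(s\pm K\eta)\le\eta/2$. Now iterate. ∎

## 5. Contracting the Lipschitz constants

By (4) and Lemma 6, there are $s_0\ge1$ and $k_1\ge\max(k_0,s_0+1)$ such that $e^\pm_{k_1+j}(\pm s_0)\le2^{-j}$ for all $j\ge0$.

Call $(k,U,V)$ a *bracket* if $k\ge k_1$, $[V,U]\subset[-s_0,s_0]$, the *gap* $g=U-V$ is at least $2^{-k}$, and
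$$e^+_{k+j}(U)\le2^{-j}g,\qquad e^-_{k+j}(V)\le2^{-j}g\qquad(j\ge0).$$
Thus $(k_1,s_0,-s_0)$ is a bracket.

**Lemma 7.** There are $C,c>0$ such that, for every bracket, $j\ge0$, $R=R_{k+j}$ and $t\ge1$, with probability at least $1-Ct^{-c}$,
$$e^VD-t2^{-j}gW_R\le d\le e^UD+t2^{-j}gW_R\quad\text{on }S_R\times S_R .$$

*Proof.* Let $R'=L^iR$ with $i\ge1$. By (1) and (D2), with probability at least $1-CL^{-ci}$ the $D$-diameter of $S_R$ is less than $D(S_R,\partial S_{R'/2})$.

On this event, $D$-geodesics between $u,v\in S_R$ stay in $S_{R'}$. Also, a path from $u$ that leaves $S_{R'}$ has an initial segment in $S_{R'}$ whose endpoints are at $D$-distance more than $D(u,v)$. Hence
$$e^{-U}d(u,v)\le D(u,v)+X^+_{R'},\qquad D(u,v)\le e^{-V}d(u,v)+X^-_{R'} .$$
By Hölder's inequality, $\mathbb E[X^\pm_{R'}/W_R]\le L^{Ci}2^{-j}g$. Choose $i$ with $L^{Ci}\asymp\sqrt t$ and use Markov's inequality. ∎

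**Proposition 8.** There is $n\ge2$ such that for every bracket $(k,U,V)$ there is a bracket $(k+n,U',V')$ with $[V',U']\subset[V,U]$ and gap $(1-1/n)g$.

**Proof of Theorem 3.** Iterating Proposition 8 gives nested brackets at levels $k_1+in$ with gaps $g_i=2s_0(1-1/n)^i$. Let $\log c$ be their common point. Apply Lemma 7 with $j=0$ and $t=g_i^{-1/2}$, and bound the $D$-diameter by (D2). Since $g_i$ is a constant times a negative power of $R_{k_1+in}$, this proves the theorem along these scales. Their successive ratios are bounded, so it follows for all $R$ after decreasing $\alpha$. ∎

We deduce Proposition 8 from a rigidity statement. In it, everything except $h,D,p,\rho$ may depend on $n$. "With high probability" means with probability tending to $1$ as $n\to\infty$.

**Proposition 9.** Let $\mathsf d$ be lengths coming from rules whose ranges tend to $0$. Let $\lambda^-<\lambda^+$ lie in a fixed compact subset of $(0,\infty)$, and let $N\to\infty$ with $N\le\log n$. Put
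$$\mathsf g=\lambda^+-\lambda^-,\qquad\tau=\mathsf g/\sqrt n,\qquad\Delta^+=\lambda^+D-\mathsf d,\qquad\Delta^-=\mathsf d-\lambda^-D,$$
where $\Delta^\pm$ are functions of pairs of points. The following cannot both hold.

* **(H1)** For every fixed $A$ and for $R\in\{1,N\}$, with high probability $\Delta^\pm\ge-\tau W_R$ on $S_{AR}\times S_{AR}$.
* **(H2)** There are $p,\rho\in(0,1/8]$ such that for each sign and all large $n$, with probability at least $p$ some $u,v\in S_N$ satisfy $|u-v|\ge\rho N$ and $\Delta^\pm(u,v)\le\tau W_N$.

**Proof of Proposition 8.** Suppose that for every large $n$ some bracket $(k,U,V)$ fails. Put $R=R_{k+n}$ and $\theta=2g/n$.

If $e^+_{k+n}(U-\theta)\le\theta/(4K)$, then Lemma 6 shows that $(k+n,U-g/n,V)$ is a bracket. The other sign is symmetric. Therefore
$$e^+_{k+n}(U-\theta)>\frac\theta{4K},\qquad e^-_{k+n}(V+\theta)>\frac\theta{4K}.\tag{6}$$

Fix a sign. Let $\ell_1,\ell_2$ and $X=X_R$ refer to the parameter $U$ or $V$, so that $\|X/W_R\|_q\le2^{-n}g$. Let $E$ be the event that some path $P:u_0\to v_0$ in $S_R$, of diameter at least $\rho_0R$, satisfies
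$$\ell_1(P)\le e^\theta\ell_2(u_0,v_0;S_{2R}).$$
Here $\rho_0\le1/8$. Off $E$, a chain with $e^\theta\mathrm{cost}>\mathrm{len}$ is a single path of diameter less than $\rho_0R$. By (3), the error appearing in (6) is thus at most
$$X+2\theta\big(X+\omega_R(\rho_0)+\omega_R1_E\big).$$
For a small fixed $\rho_0$, (2), (D2) and (6) give $\mathbb P(E)\ge2p$, with $p>0$ independent of $n$.

On $E$, take a subpath of $P$ whose endpoints satisfy $|u-v|_\infty=\rho R$, where $\rho\le\rho_0$. Applying the definition of $X$ to the two remaining parts of $P$ gives
$$\ell_1(u,v)\le\ell_2(u,v;S_{2R})+2X+2\theta(X+\omega_R).$$
For small fixed $\rho$ and large $n$, (3) and Lemma 7 give $\ell_2(u,v;S_{2R})<\ell_2(S_R,\partial S_{2R})$ outside an event of probability $p/2$. In that case $\ell_2(u,v;S_{2R})=\ell_2(u,v)$. So with probability at least $3p/2$ there is such a pair with
$$\ell_1(u,v)-\ell_2(u,v)\le O_{\mathbb P}(g/n)\,W_R.\tag{7}$$

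Choose $N=L^i\le\log n$ with $i\to\infty$, and put $k'=k+n-i$. Fix $A$. By Lemma 7 and (5), for large $A'$ it holds with probability close to $1$ that all nearly shortest $d$-paths and $d_{k'}$-paths between points of $S_{AR}$ stay in $S_{A'R}$. By (5) again,
$$\sup_{S_{AR}\times S_{AR}}|d-d_{k'}|=O_{\mathbb P}(4^{-k'})W_R,\qquad4^{-k'}\le4^{-n}Ng .$$
The same holds with $R/N$ in place of $R$.

Rescale space by the integer $R/N$, and let $\mathsf d$ be the rescaled $d_{k'}$. Take $\lambda^+=e^U$ and $\lambda^-=e^V$, so that $\mathsf g\asymp g$. Lemma 7 gives (H1), and (7) gives (H2). This contradicts Proposition 9. ∎

## 6. Local obstructions are unlikely

From now on assume (H1) and (H2). We will reach a contradiction in Section 7. Normalize $h$ so that $W_1=1$.

Put $(\ell_1,\ell_2)=(\lambda^+D,\mathsf d)$ for the sign $+$, and $(\ell_1,\ell_2)=(\mathsf d,\lambda^-D)$ for the sign $-$. A path $\pi:a\to a'$ in an open set $O$ is *$t$-loose in $O$* if, for some $x,x'\in O$,
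$$\ell_1(\pi)>\ell_1(a,x;O)+\ell_2(x,x';O)+\ell_1(x',a';O)+t .$$
Looseness persists when $O$ is enlarged. Fix a sign for this section.

A *template* consists of the following deterministic data:

* an integer $A$ and a number $\kappa_0\in(0,1)$;
* disjoint compact connected sets $\Sigma_1,\Sigma_2\subset\overline B_A$, each meeting $\partial B_A$;
* a compact set $J\subset B_A$ whose interior contains a path between $E_1=J\cap\Sigma_1$ and $E_2=J\cap\Sigma_2$;
* an open set $O$ with $\overline O\subset J\setminus(\Sigma_1\cup\Sigma_2)$.

Let $\Lambda=D(E_1,E_2;J)<\infty$. A *passage* is a path in $B_{A+1}$ between $E_1^{\kappa_0}$ and $E_2^{\kappa_0}$ of $D$-length at most $\Lambda+\kappa_0W_1$.

Let $H_n\in\mathcal F(B_{A+5})$ be the event that every path within distance $\kappa_0$ of a passage has a subpath that is $\kappa_0\mathsf gW_1$-loose in $O$.

**Lemma 10.** For every template, $\mathbb P(H_n)\to0$.

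Suppose instead that $\mathbb P(H_n)$ is bounded below along a subsequence, and restrict to it. We will show that macroscopic near-geodesics cannot avoid loose subpaths, contrary to (H2).

### 6.1 A penalized length

The constants $r,\eta,\theta$ will be chosen below. Let $\mathsf A,\mathsf B\subset\overline S_N$ be closed squares at distance at least $\rho N/2$. The *sites* are the points of $r\mathbb Z^2\cap S_{2N}$ at distance more than $2r$ from $\mathsf A\cup\mathsf B$.

A path is *marked at* a site $z$ if it has a subpath $\pi\subset B_{2r}(z)$ with this property: every path within distance $\kappa_0$ of $\pi$ has a subpath that is $\eta\mathsf gW_r(z)$-loose in $B_{2r}(z)$.

For paths $P$ from $\mathsf A$ to $\mathsf B$, put
$$\mathcal L(P)=D(P)+\theta\sum_{z:\ P\text{ marked at }z}W_r(z),\qquad\mathcal L_*=\inf_P\mathcal L(P),\qquad F=\mathcal L_*-D(\mathsf A,\mathsf B).$$
Call $P$ *optimal* if $\mathcal L(P)\le\mathcal L_*+\theta\min_zW_r(z)$.

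**Lemma 11.** There are constants $r,\eta,\theta,M_0,M_1$ and a finite set $\mathscr F\subset C_c^\infty(B_{5r/4})$, all independent of $n,\mathsf A,\mathsf B$, and events $G=G(n)\in\mathcal F(B_{12r})$ of probability at least $1-p_*$, such that the following holds for large $n$.

Suppose $G_z$ occurs and some optimal path meets the cell of the site $z$. Then for some $f\in\mathscr F$, writing $f_z=f(\cdot-z)$:

1. every optimal path for $h+f_z$ is marked at $z$;
2. $F(h+f_z)\le F(h)+M_0W_r(z)$;
3. $|(h,f_z)_\nabla|\le M_1$, where $(\cdot,\cdot)_\nabla$ is the Dirichlet pairing.

*Proof.* Translate $z$ to $0$ and measure lengths in units where $W_r=1$. We choose deterministic parameters in order, so that each of (i)–(vii) below has probability at least $1-p_*/7$, uniformly in $n$. The event $G$ is their intersection.

**Choice of parameters.**

(i) Choose a finite set $\mathcal W\subset\mathbb Z^2$ such that the translate of $H_n$ by some $w\in\mathcal W$ occurs. Many widely separated points suffice, by (G2) and Chebyshev's inequality.

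(ii) Choose an integer $r$ such that, for all $w\in\mathcal W$, we have $B_{A+5}(w)\subset B_{r/2}$ and the translate of $\Lambda$ is at most $m/2$. Here $m=D(\partial B_{3r/4},\partial B_r)$. This is possible because $m/W_1\to\infty$ in probability.

(iii) Call a point of $r\mathbb Z^2$ *near* if it lies in $\overline B_{7r}$. Choose $b\le1\le M_0$ such that:

* $m\ge b$, and $W_1(w)\ge b$ for all $w\in\mathcal W$;
* $W_r(z')\le M_0$ for all near $z'$;
* $\partial B_{3r/2}$ has $D$-diameter less than $M_0$ inside $B_{2r}\setminus\overline B_{5r/4}$.

Put $\eta=b\kappa_0$ and $\kappa=\eta/100$.

(iv) Choose $\delta<r/100$ such that all discs in $B_{2r}$ of radius at most $5\delta$ have internal $D$-diameter less than $\kappa$.

Fix a finite $\delta/2$-net of $\partial B_r$. We make the following construction for each $w\in\mathcal W$ and each pair of net points $u_1,u_2$ with $|u_1-u_2|>3\delta$.

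Translate the template to $w$, keeping its notation. Call $I_i=\overline B_\delta(u_i)$ the *mouths*. Extend $\Sigma_i$ to a compact connected set $T_i$ by an arc to $u_i$ whose interior lies in $B_r\setminus\overline B_A(w)$. Choose the arcs so that $T_1\cup I_1$ and $T_2\cup I_2$ are disjoint. Put $\Gamma=T_1\cup J\cup T_2$, and let $\varrho$ denote Euclidean distance to $\Gamma$.

Take $\beta>0$ so small that, for all these finitely many choices:

* $\Gamma^{4\beta}\subset B_r\cup B_{\delta/2}(u_1)\cup B_{\delta/2}(u_2)$;
* the $4\beta$-neighbourhoods of $T_1\cup I_1$, $T_2\cup I_2$ and $O$ are pairwise disjoint;
* $J^{4\beta}\subset B_{A+1}(w)$ and $J^{4\beta}\cap T_i^{4\beta}\subset E_i^{\kappa_0}$.

The *wall* is $\{2\beta\le\varrho\le3\beta\}$ with the open mouths removed.

(v) Choose $M$ such that each $T_i$ has $D$-diameter less than $e^{\xi M}\kappa$ inside $T_i^{\beta/2}$, and each path in $B_{2r}$ of Euclidean diameter at least $\beta$ has $D$-length more than $e^{-\xi M}(M_0+1)$.

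(vi) Choose $\zeta<\delta/4$ such that all discs in $B_{2r}$ of radius at most $2\zeta$ have internal $D$-diameter less than $e^{-\xi M}\kappa$.

Let $f=M(\chi_2-\chi_1)$, where $\chi_1,\chi_2$ are smooth and $[0,1]$-valued, and:

* $\chi_1$ equals $1$ on $(T_1\cup T_2)^{\beta/2}$ and is supported in $(T_1\cup T_2)^\beta$;
* $\chi_2$ equals $1$ on the wall and is supported in $\{\beta<\varrho<4\beta\}\setminus\bigcup_i\overline B_{\delta-\zeta}(u_i)$.

These functions form $\mathscr F$. Note that $f\le0$ on $J$ and outside $B_r$, and that $f=0$ on $O^\beta$.

(vii) Choose $M_1$ such that $|(h,f)_\nabla|\le M_1$ for all $f\in\mathscr F$.

Finally put $\theta=\kappa/(225M_0e^{\xi M})$. Then the near sites contribute at most $\kappa$ to the penalty, for $h$ and for each $h+f$. The slack in the definition of optimality is also at most $\kappa$. Primes will refer to $h+f$.

**Surgery.** The weights and marking rules at sites that are not near are the same for $h$ and $h+f$. Replacing portions of a path by paths in $B_{2r}$ creates no mark at such a site. So such a replacement raises the penalty by at most $\kappa$, even if we also change the field. In particular, no such replacement can shorten an optimal path by more than $2\kappa$.

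**The perturbation gives a gain.** Let $P$ be optimal and meet the cell of $0$. Let $v_1,v_2$ be its first and last points in $\overline B_r$. Its length between them is at least $m\ge100\kappa$. By (iv) and surgery, $|v_1-v_2|>4\delta$. Choose net points $u_i$ within $\delta/2$ of $v_i$, choose $w$ as in (i), and take the corresponding $f$.

Inside $B_{2r}$, each mouth has $D$-diameter less than $\kappa$. By (iv) and (vi), it has $D'$-diameter less than $3\kappa$. Using also (v), any point of $I_1$ can be joined to any point of $I_2$ by a path in $B_{2r}$ of $D'$-length at most $\Lambda+9\kappa$. Inserting such a path in $P$ gives
$$\mathcal L'_*\le\mathcal L_*-m+\Lambda+11\kappa\le\mathcal L_*-39\kappa.\tag{8}$$
Rerouting paths between their first and last visits to $\partial B_{3r/2}$ gives $D(\mathsf A,\mathsf B)\le D'(\mathsf A,\mathsf B)+M_0$. This proves assertion 2. Assertion 3 is (vii).

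**The gain forces a passage.** Let $\pi$ be optimal for $h+f$. By (iii) and surgery, its $D'$-length between its first and last visits to $\partial B_{3r/2}$ is at most $M_0+2\kappa$. By (v), it cannot cross the wall. So each subpath avoiding the open mouths is either *inner*, meaning $\varrho<3\beta$ throughout, or *outer*, meaning $\varrho>2\beta$ throughout. On outer subpaths $f\ge0$.

Erase the part of $\pi$ between its first visit to a mouth and its last visit to that mouth. If it afterwards visits the other mouth, do the same there. At most three subpaths remain, and the first and last are outer.

Suppose the middle one is absent or outer. Reconnecting across the mouths then gives $\mathcal L_*\le\mathcal L'_*+4\kappa$, contradicting (8).

So the middle subpath is inner and joins the two mouths. By surgery, its $D'$-length is at most $\Lambda+11\kappa$. It contains a minimal subpath $\pi_0$ between the closures of $T_1^{3\beta}$ and $T_2^{3\beta}$. This subpath lies in $J^{4\beta}$, joins $E_1^{\kappa_0}$ to $E_2^{\kappa_0}$, and has $f\ge0$ on it. Since $11\kappa\le\kappa_0W_1(w)$, it is a passage for $h$.

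By (i), every path within distance $\kappa_0$ of $\pi_0$ has a subpath that is $\eta\mathsf g$-loose in $O$ for $h$. For large $n$ the range of $\mathsf d$ is less than $\beta$, so the same holds for $h+f$. Thus $\pi$ is marked at $0$. ∎

### 6.2 The penalty is macroscopic

Let $Y$ be the infimum, over paths from $\mathsf A$ to $\mathsf B$, of the sum of $W_r(z)1_{G_z}$ over sites whose cells the path meets.

Each such path has a subpath in $S_{3N/2}$, of diameter at least $\rho N/16$, that stays at distance at least $\rho N/8$ from $\mathsf A\cup\mathsf B$. By Lemma 5 there is $b_0>0$ such that, for large $n$,
$$\mathbb P\big(Y\ge2b_0W_N\text{ for all choices of }\mathsf A,\mathsf B\big)\ge1-p/4.\tag{9}$$

We claim that there is $t>0$ such that, for any deterministic choice of the squares,
$$\mathbb P(F\le tW_N,\ Y\ge2b_0W_N)\to0.\tag{10}$$

For $0\le\iota\le t\le b_0$, let
$$\mathcal E(\iota)=\{F\le(t+\iota)W_N,\ Y\ge(2b_0-\iota)W_N\}.$$
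Fix $\iota<\iota'\le t$, and put
$$\Psi_z=\frac{W_r(z)}{W_N}\,1_{\mathcal E(\iota')}\,1\{\text{every optimal path is marked at }z\}.$$
By the definition of $F$, we have $\sum_z\Psi_z\le(2t/\theta)1_{\mathcal E(\iota')}$.

Adding $f_z$ leaves $W_r(z)$ and $W_N$ unchanged, and decreases $Y$ by at most $29^2\max_{z'}W_r(z')$. By (1), $\max_{z'}W_r(z')/W_N\to0$ in probability.

So on $\mathcal E(\iota)$, outside an event of probability $o(1)$, each field $h+f_z$ supplied by Lemma 11 lies in $\mathcal E(\iota')$. Summing along one optimal path gives
$$\sum_z\sum_{f\in\mathscr F}\Psi_z(h+f_z)\,1\{|(h,f_z)_\nabla|\le M_1\}\ge b_0 .$$
By the Cameron–Martin formula, each summand has expectation at most $e^{M_1+(f,f)_\nabla/2}\,\mathbb E\Psi_z$. Therefore
$$\mathbb P(\mathcal E(\iota))\le Ct\,\mathbb P(\mathcal E(\iota'))+o(1),$$
where $C$ does not depend on $t,\iota,\iota'$ or the squares.

Choose $t$ with $Ct\le1/2$. Iterating along $0=\iota_0<\dots<\iota_j\le t$ gives $\limsup_n\mathbb P(\mathcal E(0))\le2^{-j}$ for every $j$. This proves (10).

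### 6.3 Proof of Lemma 10

Let $u,v$ be as in (H2), and let $\pi:u\to v$ satisfy $\ell_1(\pi)\le\ell_1(u,v)+\tau W_N$. Suppose a subpath of $\pi$ is $s$-loose in some $B_{2r}(z)$. By (H1) and (H2),
$$\ell_1(\pi)>\ell_1(u,x)+\ell_2(x,x')+\ell_1(x',v)+s\ge\ell_2(u,v)-2\tau W_N+s\ge\ell_1(\pi)-4\tau W_N+s .$$
So $s<4\tau W_N$.

With high probability $\min_zW_r(z)\ge N^{-C}W_N$, by Gaussian tail bounds. Since $N\le\log n$, it follows that $\pi$ has no $\eta\mathsf gW_r(z)$-loose subpath in any $B_{2r}(z)$. Hence every path within distance $\kappa_0$ of $\pi$ is unmarked.

We next find such a path $P:u\to v$ with $D(P)\le D(u,v)+o(1)W_N$. For the sign $+$, take $P=\pi$.

For the sign $-$, (H1) and (D1) show that $\pi\subset S_{A'N}$, except with probability that is small when $A'$ is large. Cut $\pi$ into $j=\lceil n^{1/4}\rceil$ pieces of equal $\mathsf d$-length, and replace each by a $D$-geodesic. By (H1) and (H2), the resulting path $P$ satisfies
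$$\lambda^-D(P)\le\mathsf d(\pi)+j\tau W_N\le\lambda^-D(u,v)+(j+2)\tau W_N,$$
and $j\tau\to0$. All old and new pieces have $D$-diameter $O_{\mathbb P}(n^{-1/4})W_N$. By (D3) and scaling, their Euclidean diameters are $O_{\mathbb P}(Nn^{-c})\to0$. So $P$ is within distance $\kappa_0$ of $\pi$, except with probability $o(1)$.

Now divide $\overline S_N$ into a fixed number of congruent closed squares of Euclidean diameter at most $\rho N/4$. Take the number so large that, with probability at least $1-p/4$, they all have $D$-diameter at most $tW_N/3$. The unmarked path $P$ then shows that $F\le tW_N$ for the squares containing $u$ and $v$.

By (H2) and (9), with probability at least $p/2-o(1)$ one of finitely many pairs of squares has $F\le tW_N$ and $Y\ge2b_0W_N$. This contradicts (10). ∎

## 7. Proof of Proposition 9

For fixed $x\ne y$, let $P=P_{xy}:[0,1]\to\mathbb C$ be the $D$-geodesic, parametrized at constant speed. By the Schoenflies theorem there is a homeomorphism $\psi$ of the plane with $\psi(t)=P(t)$ for $t\in[0,1]$. Put
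$$O_a=\psi\big((a,1-a)\times(-1,1)\big).$$

We will use the following consequence of uniqueness and the Arzelà–Ascoli theorem. Paths whose endpoints and $D$-lengths converge to those of $P$ converge to $P$. The same holds for each segment of $P$.

**Lemma 12.** Let $a\in(0,1/2)$ and $\kappa>0$ be random variables not depending on $n$. For either sign, the probability that every path within distance $\kappa$ of $P$ has a subpath that is $\kappa\mathsf g$-loose in $O_a$ tends to $0$.

*Proof.* Choose $A$ with $P\cup\overline O_a\subset B_A$. Follow the rays $\psi((-\infty,0])$ and $\psi([1,\infty))$ from $x$ and $y$ until they hit $\partial B_A$. These two arcs meet $P\cup\overline O_a$ only at $x$ and $y$.

Using finitely many small rational discs, thicken the two arcs within $\overline B_A$ to get $\Sigma_1,\Sigma_2$. Similarly thicken $\overline O_a$ to get $O$, and $P\cup\overline O$ to get $J$.

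Then $\Lambda\le D(x,y)$, and $E_1,E_2$ can be made arbitrarily close to $x,y$. So, with a small rational $\kappa_0<\kappa/2$, every passage is within distance $\kappa/2$ of $P$. For this template, the event in the statement implies $H_n$.

The template is random, but it belongs to a fixed countable family and does not depend on $n$. So Lemma 10 applies. ∎

The next lemma produces exact intersections with geodesics. Approximate intersections would not suffice, because $\mathsf g$ may tend to zero arbitrarily fast.

**Lemma 13.** Fix $\epsilon\in(0,1/4]$. A.s. there are $a\in(0,\epsilon)$, $\kappa>0$, a rational $\epsilon'\in(0,1/4]$, and rational points $x_1,x_2,y_1,y_2$ with the following property. Every path within distance $\kappa$ of $P$ has a subpath in $O_a$ whose endpoints $z_1,z_2$ satisfy:

1. $D(x,z_1)$ and $D(y,z_2)$ are at most $2\epsilon D(x,y)$;
2. $z_1,z_2\in P_{x_iy_j}([\epsilon',1-\epsilon'])$ for some $i,j$;
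3. the segment of $P_{x_iy_j}$ from $z_1$ to $z_2$ lies in $O_a$ and contains $P([\epsilon,1-\epsilon])$.

*Proof.* Apply (D4) to the $D$-balls of radius $\epsilon D(x,y)$ about $x$ and $y$. The two confluence points lie on $P$. By uniqueness, every geodesic between sufficiently small neighbourhoods of $x$ and $y$ contains $P([\epsilon,1-\epsilon])$. Choose $a<\epsilon/2$ so that $P(2a)$ and $P(1-2a)$ are interior to these neighbourhoods.

Work in the coordinates given by $\psi$. Choose rational points $x_1,x_2$ close to $P(2a)$, one above the axis and one below. Choose $y_1,y_2$ likewise near $P(1-2a)$. If they are close enough, all four geodesics $P_{x_iy_j}$ are close to $P|_{[2a,1-2a]}$, and so lie in $O_a$.

Let $V_x$ be the union of the geodesics from $x_1$ and $x_2$ to $P(\epsilon)$. Let $V_y$ be the union of those from $P(1-\epsilon)$ to $y_1$ and $y_2$. By uniqueness, $P_{x_iy_j}$ consists of branch $i$ of $V_x$, then $P([\epsilon,1-\epsilon])$, then branch $j$ of $V_y$. We may assume that $V_x$ and $V_y$ lie within $D$-distance $2\epsilon D(x,y)$ of $x$ and $y$ respectively.

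Take $\delta>0$ smaller than the absolute heights of the four points. Each of $V_x,V_y$ contains a top-to-bottom crossing of the rectangle $[a,1-a]\times[-\delta,\delta]$. For small $\kappa$, any path within distance $\kappa$ of $P$ contains a left-to-right crossing of this rectangle whose interior lies in $O_a$.

This crossing meets $V_x$ at some point $z_1$ and $V_y$ at some point $z_2$. The four rational points are outside the rectangle, which provides $\epsilon'$. ∎

We now apply Lemmas 12 and 13 three times. In each case $\kappa$ may be decreased freely.

**Step 1: $\mathsf d/\lambda^-\to D$ locally uniformly in probability.**

The subpath in Lemma 13 has $\mathsf d$-length at least
$$\mathsf d(z_1,z_2)=\lambda^-D(z_1,z_2;O_a)+\Delta^-(z_1,z_2).$$
Hence
$$\text{it is $t$-loose in $O_a$, for the sign $-$, whenever }t<\Delta^-(z_1,z_2).\tag{11}$$
By (H1) and property 1, with high probability
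$$\Delta^-(z_1,z_2)\ge\Delta^-(x,y)-8\lambda^+\epsilon D(x,y)-2\tau .$$
Since $\mathsf g$ is bounded and $\epsilon$ is arbitrary, Lemma 12 and (H1) give $\Delta^-(x,y)\to0$ in probability. This holds for every fixed pair, and (H1) supplies asymptotic equicontinuity. The claim follows.

**Step 2: for all fixed $x\neq y$, $\epsilon\in(0,1/4]$ and $\delta>0$,**
$$\mathbb P\Big(\Delta^+\big(P_{xy}(\epsilon),P_{xy}(1-\epsilon)\big)>\delta\mathsf g\Big)\to0.\tag{12}$$

Put $w=P(\epsilon)$ and $w'=P(1-\epsilon)$. The unique $D$-geodesic between them lies in $O_a$, so
$$\min_{z\in\partial O_a}\big(D(w,z)+D(z,w')\big)>D(w,w').$$
By Step 1, with high probability $\mathsf d(w,w';O_a)=\mathsf d(w,w')$. By property 3, the subpath in Lemma 13 then has $\lambda^+D$-length at least
$$\lambda^+D(z_1,w;O_a)+\mathsf d(w,w';O_a)+\lambda^+D(w',z_2;O_a)+\Delta^+(w,w').$$
So it is $t$-loose in $O_a$, for the sign $+$, whenever $t<\Delta^+(w,w')$. Lemma 12 gives (12).

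**Step 3: the contradiction.**

Apply Lemma 13 with $\epsilon=1/4$. The data $x_i,y_j,\epsilon'$ take countably many values and do not depend on $n$. So (12) applies to all four geodesics $P_{x_iy_j}$, with $\epsilon'$ in place of $\epsilon$.

Along a $D$-geodesic, $\Delta^+$ is superadditive, by the triangle inequality for $\mathsf d$. By (H1), with high probability it is at least $-\tau$ on each segment. Hence $\Delta^+(z_1,z_2)\le o_{\mathbb P}(\mathsf g)$, uniformly over all pairs $z_1,z_2$ arising in Lemma 13.

But $\Delta^++\Delta^-=\mathsf gD$ and $D(z_1,z_2)\ge D(x,y)/2$. So with high probability all these pairs satisfy
$$\Delta^-(z_1,z_2)\ge\mathsf gD(x,y)/3 .$$
Take $\kappa<D(x,y)/3$. By (11), with high probability every path within distance $\kappa$ of $P$ has a subpath that is $\kappa\mathsf g$-loose in $O_a$ for the sign $-$. This contradicts Lemma 12.

This proves Proposition 9, and with it Theorems 3 and 1. ∎
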